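\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
{\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\bS}{\mathbb S}
\newcommand{\OO}{\mathcal O}
\newcommand{\FF}{\mathcal F}
\newcommand{\CC}{\mathcal C}
\newcommand{\LL}{\mathcal L}
\newcommand{\YY}{\mathcal Y}
\newcommand{\sA}{\mathscr A}
\newcommand{\mg}{\mathfrak m}
\newcommand{\bT}{\mathbf T}
\newcommand{\cV}{\check V}
\newcommand{\cD}{\check D}
\newcommand{\cS}{\check\Sigma}
\newcommand{\si}{\sigma}
\newcommand{\La}{\Lambda}
\newcommand{\ot}{\otimes}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
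\newcommand{\NE}{\mathrm{NE}}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\Coh}{\operatorname{Coh}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Pf}{\noindent{\it Proof}}
\newcommand{\ed}{\qed\vspace{3mm}}

\title[Arithmetic mirror symmetry for complete intersections]{Arithmetic mirror symmetry for\\ Calabi--Yau complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove homological mirror symmetry for the Batyrev--Borisov complete intersections of dimension at least three attached to an irreducible nef partition, whenever both ambient toric varieties can be chosen smooth. We embed the perfect complexes on a projective family, defined over a ring of power series with integer coefficients, into the relative Fukaya category. Over a Novikov field of any characteristic, and over $\Z((q))$, the family becomes smooth and the embedding becomes an equivalence. The result covers every Calabi--Yau complete intersection of dimension at least three in projective space, in both directions, and every indecomposable one in a product of projective spaces.
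\end{abstract}
\maketitle

\centerline{\sc Introduction}
\medskip

Kontsevich's homological mirror symmetry conjecture \cite{Kon} identifies the Fukaya category of a compact Calabi--Yau manifold with the derived category of its mirror. Apart from tori, it has been established for projective K3 surfaces \cite{SeiQ,HK}, for hypersurfaces in projective space \cite{Sh15}, for generalized Greene--Plesser mirrors \cite{SS}, and for a large class of toric hypersurfaces \cite{GHHPS2}. The complete intersections of Batyrev and Borisov \cite{BB} have remained open, beginning with the intersection of two cubics in $\C\PP^5$.

In dimension one the conjecture has an arithmetic form, due to Lekili--Perutz \cite{LPe} and Lekili--Polishchuk \cite{LPo}. The Fukaya category of a torus relative to $n$ points is defined over $\Z[[t_1,\ldots,t_n]]$. Its mirror is a smoothing of a cycle of projective lines, in which $t_i$ smooths the $i$th node. In this paper we show that the same mechanism governs complete intersections, and we use it to prove Kontsevich's conjecture for them.

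Let $M,N$ be dual lattices of rank $n$. Let $V$ be a smooth projective toric variety over $\C$ with fan $\Sigma$ in $N_\R$, and $\cV$ a smooth projective toric scheme over $\Z$ with fan $\cS$ in $M_\R$. Suppose that their sets of primitive ray generators are partitioned into nonempty subsets,
$$P=P_1\sqcup\ldots\sqcup P_r\subset N,\qquad A=A_1\sqcup\ldots\sqcup A_r\subset M.$$
Write $D_p\subset V$ and $\cD_a\subset\cV$ for the toric divisors, and put $H_k=\sum_{p\in P_k}D_p$, $E_k=\sum_{a\in A_k}\cD_a$. We call $(V,\cV)$ a {\it smooth Batyrev--Borisov pair} if all $H_k$ and $E_k$ are nef and their polytopes $\Delta_k\subset M_\R$ and $\nabla_k\subset N_\R$ satisfy
$$\Delta_k\cap M=A_k\cup\{0\},\qquad \nabla_k\cap N=P_k\cup\{0\}.$$
Such a pair consists of two dual nef partitions, each with a smooth projective crepant resolution. It is {\it irreducible} if no sum $\nabla_J=\sum_{k\in J}\nabla_k$ over a nonempty proper subset $J\subset\{1,\ldots,r\}$ has $0$ in its relative interior.

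On the A-side we take the complete intersection $X\subset V$, of dimension $d=n-r$, defined by
\begin{equation}\tag{A}\label{X-eq}
\sum_{a\in A_k}e^{-\nu\varphi(a)}z^a=1,\qquad k=1,\ldots,r.
\end{equation}
Here $\varphi$ is a strictly convex function fixed in Sec.\ \ref{toric-sec}, and $\nu\gg0$. Let $D$ be the intersection of $X$ with the toric boundary. The relative Fukaya category $\FF(X,D)$ of Perutz and Sheridan \cite{PS} is linear over a ring $R=\Z[[\NE]]$ which contains a variable $t_p$ for each $p\in P$. It also contains the subring $R_0$ of series in the effective curve classes of $V$, and we write $\mg_0\subset R_0$ for the series without constant term. On the B-side, for $b=(b_p)\in R^P$, let $Y(b)\subset\cV_R$ be defined by
\begin{equation}\tag{B}\label{Y-eq}
x^{A_k}\Bigl(1-\sum_{p\in P_k}b_pz^p\Bigr)=0,\qquad k=1,\ldots,r,
\end{equation}
where $x^{A_k}$ is the canonical section of $\OO(E_k)$.

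\medskip\noindent
{\bf Theorem A.} {\it Let $(V,\cV)$ be an irreducible smooth Batyrev--Borisov pair with $d\ge3$. There is a flat projective scheme $\YY$ over $R$ with the following properties.

(i) $\YY\simeq Y(t)$ over $R/\mg_0R$. If all $H_k$ are ample, or all $E_k$ are ample, or more generally the pair is ambient (Definition \ref{ambient-def}), then $\YY\simeq Y(b)$ over $R$ for some $b_p\in t_p(1+\mg_0)$.

(ii) There is a fully faithful $R$-linear functor $\Perf(\YY)\to D^\pi\FF(X,D)$.

(iii) Let $\kappa=\sum\kappa_pD_p$ be an ample $\R$-divisor with all $\kappa_p>0$. Let $\La$ be the Novikov field over an arbitrary field, or, if $\kappa$ is integral, the ring $\Z((q))$. Make $\La$ an $R$-algebra by $t_p\mapsto q^{\kappa_p}$. Then $\YY_\La$ is smooth over $\La$ with trivial canonical bundle, and there is a $\La$-linear equivalence
$$D^\pi\FF(X,\kappa;\La)\simeq D^b(\Coh\YY_\La).$$}

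Here $\FF(X,\kappa;\La)$ is the Fukaya category of $X$ with K\"ahler class $\kappa$, in the version of \cite{PS} that is also used in \cite{GHHPS2,BH}. We recall it in Sec.\ \ref{relFuk-sec}.

As in \cite{LPo}, the homogeneous coordinate ring of $\YY$ is the Floer algebra of a sequence of Lagrangian sections $L_i$. We cannot count all the triangles, and two arguments take the place of that count. The first is symplectic. Each component of the central fiber is mirror to a Lagrangian torus in $X\setminus D$, and the tori of two adjacent components become Lagrangian isotopic once a single divisor $D_p$ is put back. This forces the two components to be smoothed by the equation $xy=t_p$, with coefficient exactly $1$ (Proposition \ref{wall-prop}). The second is algebraic. These equations determine $\YY$ modulo $\mg_0$, and a convexity argument shows that this already implies smoothness over $\La$, whatever the higher terms are (Proposition \ref{smooth-prop}).

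For the classical examples a smooth $\cV$ always exists. Recall that a smooth complete intersection is determined, as a symplectic manifold, by its degrees and its K\"ahler class. We form its Fukaya category using the model \eqref{X-eq}.

\medskip\noindent
{\bf Theorem B.} {\it Let $X$ be a Calabi--Yau complete intersection of dimension at least three in a product of projective spaces. Assume that it is indecomposable: its equations do not split into two groups involving disjoint sets of factors. Let $\La$ be the Novikov field over any field.

(i) For every K\"ahler class $\kappa$ of the ambient space, $D^\pi\FF(X,\kappa;\La)$ is equivalent to the derived category of a smooth projective Calabi--Yau variety over $\La$.

(ii) Let $X\subset\C\PP^n$ have degrees $d_1,\ldots,d_r$, and give a line area $1$. Then this variety is a compactification of
$$\Bigl\{\,Z_0Z_1\cdots Z_n=\psi(q),\quad \sum_{i\in P_k}Z_i=1\ \ (k=1,\ldots,r)\Bigr\},$$
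where $\{0,\ldots,n\}=\bigsqcup P_k$ with $|P_k|=d_k$, and $\psi\in q+q^2\Z[[q]]$ does not depend on the field.

(iii) If the equations of $X$ are ample, the conjecture also holds in the opposite direction. For every toric K\"ahler class on the Batyrev--Borisov mirror of $X$, its split-closed derived Fukaya category is the derived category of a smooth complete intersection over $\La$ with the same degrees as $X$.}

\medskip

We do not treat singular ambient spaces, and we do not compute the series $b_p$. Over $R$ itself we prove an embedding and make no claim about generation.

\emph{Relation to previous work.} The closest results are the following three. Ganatra, Hanlon, Hicks, Pomerleano and Sheridan \cite{GHHPS2} treat hypersurfaces ($r=1$). They assume that $\cV$ is smooth and Fano and that the divisors $D_p\cap X$ are connected, and they exclude finitely many characteristics. On the other hand, they allow $V$ to be singular away from $X$. Ko\v{z}evnikov \cite{Koz} proves mirror symmetry for Batyrev--Borisov pairs in the large volume limit, that is, for $X\setminus D$. Bai and Haney \cite{BH} construct, for a class of toric degenerations that includes Batyrev--Borisov ones, an embedding into the Fukaya category of the perfect complexes on the $\Proj$ of a fixed point Floer cohomology ring. This overlaps with Theorem A(ii) over $\La$. Beyond the cases of \cite{GHHPS2}, they leave open the smoothness of the mirror, its equations, and generation. For Greene--Plesser mirrors, integer coefficients were achieved in \cite{GHHPS1}. We use none of these results.

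Several of our tools are borrowed. The sphere $\bS$ of Sec.\ \ref{central-sec} is due to Haase--Zharkov \cite{HZ} and Gross \cite{Gr}. Cutting off small monomials goes back to Mikhalkin \cite{Mi} and Abouzaid \cite{Ab06}, and the $L_i$ are modelled on the sections of \cite{Ab06,Han}. That a homogeneous coordinate ring essentially determines the $A_\infty$-structure is an idea of Polishchuk \cite{Pol}. Complex conjugation is used to exclude noncommutative deformations in \cite{ShV,SS,BH}. Generation is deduced from smoothness by a variant of Ganatra's argument \cite{Gan}, arranged so that it needs only the structures constructed in \cite{Sh25}.

\emph{Outline of Sections.} Section 1 describes the central fiber of the mirror and its deformations. Section 2 compares a deformation with the family \eqref{Y-eq}, proves smoothness, and constructs $\cV$ for products of projective spaces. In Section 3 we construct the Lagrangians and compute their Floer products. Section 4 contains the mirror functor and the proofs of Theorems A and B.

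\noindent
{\it Conventions.} Except in Sec.\ \ref{examples-sec}, $(V,\cV)$ is as in Theorem A. We identify a cone of $\Sigma$ or $\cS$ with its set of ray generators. The words {\it weight} and {\it homogeneous} refer to gradings by $N$. We write $D^\pi$ for the split-closed derived category and follow \cite{SeiB} for Floer theory.

\section{The central fiber and its deformations}

\subsection{Toric data and the coefficient ring}\label{toric-sec}

We have $\lan a,p\ran\ge-\delta_{kl}$ for $a\in A_k$, $p\in P_l$. Let $\lambda_a$ be the function on $M_\R$ which is linear on the cones of $\cS$, equals $1$ at $a$, and vanishes on the other rays. Since $E_k$ is nef,
\begin{equation}\label{ell-eq}
\ell_k(m):=\sum_{a\in A_k}\lambda_a(m)=\max\bigl(0,\max_{p\in P_k}-\lan m,p\ran\bigr).
\end{equation}
Dually, if $u=\sum_{p\in\tau}c_pp$ with $\tau\in\Sigma$ and $c_p\ge0$, then
\begin{equation}\label{dual-ell-eq}
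\sum_{p\in\tau\cap P_k}c_p=\max\bigl(0,\max_{a\in A_k}-\lan a,u\ran\bigr).
\end{equation}
Put $\Delta=\sum\Delta_k$ and $\nabla=\sum\nabla_k=\{u:\lan a,u\ran\ge-1\text{ for all }a\}$. If $\Pi$ is the polytope of a nef divisor on $\cV$ and $\si\in\cS$, let $\Pi^\si$ be the face on which every $a\in\si$ attains its minimum. Put $N_\si=\si^\perp\cap N$.

We fix an ample line bundle $\OO(1)=\OO(\sum\varphi(a)\cD_a)$, with strictly convex function $\varphi=\sum\varphi(a)\lambda_a$ and polytope $Q=\{u:\lan a,u\ran\ge-\varphi(a)\}$. We require that its section ring be generated in degree one, and that for all $\si\in\cS$ and $\tau\in\Sigma$,
\begin{equation}\label{polarization-eq}
Q^\si\cap\tau\ne\emptyset\ \Longrightarrow\ \nabla^\si\cap\tau\neq\emptyset .
\end{equation}
Both hold for $Q=n(j\nabla+Q_0)$ with $Q_0$ ample and $j\gg0$, because $Q^\si/nj$ tends to $\nabla^\si$.

Let $\NE\subset\Z^P$ be the monoid of vectors that pair nonnegatively with all effective nef toric divisors of $V$. Let $R=\Z[[\NE]]$, with monomials $t^\beta$, and let $\mg$ be the ideal of series without constant term. Thus $t_p=t^{\mathbf 1_p}$, where $\mathbf 1_p$ is a basis vector. Put $\partial\beta=\sum\beta_pp$ and give $t^\beta$ the weight $-\partial\beta$. Then $R_0$ is the subring of weight zero, and $\mg_0=\mg\cap R_0$.

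\begin{lem}\label{ring-lem}
(i) Let $u=\sum_{p\in\tau}c_pp$ be a lattice point of a cone $\tau\in\Sigma$. The elements of $R$ of weight $-u$ form the module $R_0\cdot\prod t_p^{c_p}$. In particular, $R/\mg_0R$ is the completed Stanley--Reisner ring of $\Sigma$.

\noindent
(ii) The multiples of $\mathbf 1_p$ form a face of $\NE$. Hence there is a homomorphism $R\to\Z[[t_p]]$ which kills all monomials other than the powers of $t_p$.
\end{lem}

\Pf. (i) Let $\beta\in\NE$ with $\partial\beta=u$. A nef toric divisor $G$ is linearly equivalent to an effective toric divisor $G'$ with zero coefficients on $\tau$. Since $\partial(\beta-c)=0$, we get $G\cdot(\beta-c)=G'\cdot\beta\ge0$. So $\beta-c\in\NE$.

(ii) Choose an ample $G$ with coefficient zero at $p$ and positive coefficients elsewhere. It stays ample and effective when the positive coefficients are varied slightly. So if $\beta\in\NE$ and $G\cdot\beta=0$, then $\beta_{p'}=0$ for all $p'\ne p$.
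\ed

\subsection{The central fiber}\label{central-sec}

Let $Y_0=E_1\cap\ldots\cap E_r$. Call $\si\in\cS$ {\it transversal} if all the sets $\si_k=\si\cap A_k$ are nonempty. Then $Y_0$ is the union of the orbit closures $Y_\si$ with $\si$ transversal. In the chart of a maximal transversal cone its coordinate ring is
\begin{equation}\label{chart-eq}
\bigotimes_{k=1}^r\ \Z[x_a:a\in\si_k]\Big/\Bigl(\prod_{a\in\si_k}x_a\Bigr).
\end{equation}
Its dualizing sheaf is trivial by adjunction. Its dual complex is
$$\bS=\{m\in M_\R:\ell_1(m)=\ldots=\ell_r(m)=1\},$$
whose cells $\bS\cap\si$ are products of simplices. A transversal cone $v$ with $r$ rays will be called a {\it vertex}. The $Y_v$ are the components of $Y_0$.

By \eqref{ell-eq}, $\bS$ is also a union of faces of $\Delta$. The moment map $V\to\Delta$ of the nef divisor $\sum H_k$ has connected fibers, and the preimage of $\bS$ is $H_1\cap\ldots\cap H_r$.

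We use two standard facts about a nef divisor $E$ with polytope $\Pi$ on a smooth projective toric scheme \cite[Sec.\ 9.2]{CLS}. Their proofs work over $\Z$. First, $\OO(E)$ has no higher cohomology. Second, the cohomology of $\OO(-E)$ lies in degree $\dim\Pi$ and is free on the negatives of the lattice points in the relative interior of $\Pi$; the cohomology of $\OO(K+E)$ is Serre dual to it.

\begin{lem}\label{cohom-lem}
(i) Let $E$ be a nef toric divisor on $\cV$ with polytope $\Pi$. The weight $u$ part of $H^*(Y_0,\OO(E))$ is the integral cohomology of the union of the cells $\bS\cap\si$ with $u\in\Pi^\si$.

\noindent
(ii) $H^*(Y_0,\OO)=H^*(\bS;\Z)\simeq H^*(S^d;\Z)$.
\end{lem}

\Pf. (i) The complex
\begin{equation}\label{cell-eq}
0\to\OO_{Y_0}\to\bigoplus_{|\si|=r}\OO_{Y_\si}\to\bigoplus_{|\si|=r+1}\OO_{Y_\si}\to\ldots,
\end{equation}
taken over transversal cones, is exact: in \eqref{chart-eq} it is the tensor product of the usual resolutions of normal crossings divisors. Now twist by $E$ and take sections of weight $u$.

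(ii) The first equality is (i). For the second, take the weight zero cohomology of the Koszul resolution of $\OO_{Y_0}$, whose terms are $\OO(-E_J)$ with $E_J=\sum_{k\in J}E_k$. By irreducibility only $J=\emptyset$ and $J=\{1,\ldots,r\}$ contribute. They give $\Z$ in degrees $0$ and $n-r$.
\ed

Put $B=\bigcup_vQ^v$. By the lemma, for $j>0$ the sheaf $\OO(j)$ has no higher cohomology on $Y_0$, and $\Gamma_j=H^0(Y_0,\OO(j))$ has the basis $z^u$, $u\in jB\cap N$. The ring $\Gamma=\bigoplus_{j\ge0}\Gamma_j$ is generated in degree one. The product of $z^u\in\Gamma_j$ and $z^{u'}\in\Gamma_{j'}$ is $z^{u+u'}$ if $u/j$ and $u'/j'$ lie in a common face $Q^v$. Otherwise $u+u'\notin(j+j')B$, and the product is zero.

\subsection{First order deformations}\label{first-order-sec}

The group $\bT=\Ext^1(\Omega_{Y_0},\OO_{Y_0})$ classifies first order deformations of $Y_0$ over $\Z$. It is graded by $N$. The {\it monomial deformation}, obtained by setting $b_p=\epsilon$ and all other $b_{p'}=0$ in \eqref{Y-eq}, has weight $p$.

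Let $p\in P_k$. A {\it $p$-wall} is a transversal cone $\rho$ with $r+1$ rays, two of which, $a$ and $a'$, lie in $A_k$, such that
$$\lan a,p\ran=\lan a',p\ran=-1,\qquad \lan b,p\ran=0\ \text{ for the other }b\in\rho.$$
It contains the vertices $v=\rho\setminus\{a'\}$ and $v'=\rho\setminus\{a\}$. Choose $\alpha\in N_v$ with $\lan a',\alpha\ran=1$, and put $\alpha'=-p-\alpha\in N_{v'}$. In the chart of $\rho$, the coordinate ring of $Y_0$ is $\Z[N_\rho][z^\alpha,z^{\alpha'}]/(z^\alpha z^{\alpha'})$. A class in $\bT_p$ deforms the relation to $z^\alpha z^{\alpha'}=c\,\epsilon$. We call $c\in\Z$ its {\it coefficient along $\rho$}. The monomial deformation has all its coefficients equal to $1$.

\begin{lem}\label{T1-lem}
We have $\bT_u=0$ unless $u\in P\cup\{0\}$. A class in $\bT_p$ is determined by its coefficients along the $p$-walls.
\end{lem}

\Pf. Let $I_a\subset\OO_{Y_0}$ be the annihilator of $x_a$, the equation of $\cD_a$. Derivations of \eqref{chart-eq} are generated by the $x_a\partial_{x_a}$, and we have an exact sequence
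$$0\to\bigoplus_{a\in A}I_a\to M\ot\OO_{Y_0}\to\Der(\OO_{Y_0})\to0.$$
The sheaf $I_a$ is resolved by the terms of \eqref{cell-eq} with $a\in\si$, so its cohomology has weight zero. Since $H^1(Y_0,\OO)=0$, the group $H^1(\Der)$ embeds in $\bigoplus H^2(I_a)$ and also has weight zero.

By \eqref{chart-eq} again, $\mathcal Ext^1(\Omega,\OO)=\bigoplus_k\OO_{W_k}(E_k)$, where $W_k$ has the ideal $\bigoplus_{a\in A_k}I_a$. Thus $W_k$ is the reduced union of the $Y_\rho$ with $|\rho|=r+1$ and $|\rho_k|=2$. A section on $W_k$ is determined by its restrictions to these $Y_\rho$, and $H^0(Y_\rho,\OO(E_k))$ has a basis indexed by the $p\in P_k$ for which $\rho$ is a $p$-wall. Both claims now follow from the exact sequence
\begin{equation}\label{T1-eq}
0\to H^1(\Der)\to\bT\to\bigoplus_kH^0(W_k,\OO(E_k)).
\end{equation}
\ed

\begin{defi}\label{ambient-def}
The pair $(V,\cV)$ is {\it ambient} if $\bT$ is generated by the monomial deformations.
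\end{defi}

\begin{lem}\label{ambient-lem}
If all $H_k$ are ample, or all $E_k$ are ample, then the pair is ambient. In both cases irreducibility is automatic.
\end{lem}

\Pf. If $H_k$ is ample, the function \eqref{dual-ell-eq} is strictly convex. This gives:

\smallskip\noindent
$(*)$ if this function is additive on a positive linear combination of elements of $P$, then these elements lie in one cone of $\Sigma$.

\smallskip\noindent
In particular, no nonempty subset of $P\setminus P_k$ satisfies a positive linear relation. This gives irreducibility when all $H_k$ are ample. If all $E_k$ are ample, then $\nabla_J$ has full dimension for $J\neq\emptyset$, and it lies in the half-space $a\ge0$ for any $a\in A_k$ with $k\notin J$. So the pair is again irreducible.

By \eqref{T1-eq}, it remains to show that $H^0(Y_0,\OO(E_k))$ is spanned by monomials, and that $H^2(I_a)=H^1(I_a(E_k))=0$ for $a\in A_k$.

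By Lemma \ref{cohom-lem}, the first claim says that $\bS\cap\{\lan\cdot,p\ran=-1\}$ is connected or empty for each $p\in P_k$. If $E_k$ is ample, this set is a cell or empty. If all $H_l$ are ample, it is the moment image of $D_p\cap\bigcap_{l\ne k}H_l$. The latter is a positive-dimensional intersection of ample divisors on $D_p$, so it is connected.

For the second claim, $I_a$ is the line bundle $\OO(K_{\cD_a}+\sum_{l\ne k}E_l)$ on $\cD_a\cap\bigcap_{l\ne k}E_l$. Its Koszul resolution has the terms $\OO_{\cD_a}(K_{\cD_a}+E_J)$ with $k\notin J$. Such a term contributes to $H^*(I_a)$ the relative interior lattice points of the face $F=\nabla_J^a$, and to $H^*(I_a(E_k))$ those of $F=\nabla^a_{J\cup k}$. In both cases the degree is $d+|J|-\dim F$. This is at least $3$ if $F$ is a point, and at most $0$ if $\dim F=n-1$. When all $E_l$ are ample these are the only possibilities.

Suppose that all $H_l$ are ample. By the resolution \eqref{cell-eq}, we only need to consider the lattice point $0$ in the first case, and points $p\in P_k$ in the second. A relative interior point of $F$ is a positive combination of all the elements of $P$ that lie in the summands $\nabla_l^a$ of $F$. In the first case these elements lie outside $P_k$, so there are none. In the second case the coefficients on $P_k$ add up to $1$, because $0\notin\nabla_k^a$. So $(*)$ applies, and the only such element is $p$. In either case $F$ is a point.
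\ed

\subsection{Directed deformations}

An {\it equivariant deformation} of $\Gamma$ is a commutative graded $R$-algebra $\Gamma_R$ reducing to $\Gamma$ modulo $\mg$, such that each $\Gamma_{R,j}$ is free on a homogeneous basis lifting the $z^u$, and the product is homogeneous. Then $\YY=\Proj\Gamma_R$ is flat and projective over $R$. By Lemma \ref{cohom-lem} and Serre duality, the modules $H^*(\YY,\OO(j))$ are free and commute with base change. Since $H^1(Y_0,\OO)=0$, the dualizing sheaf of $\YY$ is trivial.

Floer theory produces a weaker structure. A {\it directed deformation} of $\Gamma$ is an $R$-linear category $\sA$ with objects $i\in\Z$, such that:
\begin{itemize}
\item $\sA(i,j)=0$ for $i>j$, and $\sA(i,i)=R$;
\item for $i<j$, the module $\sA(i,j)$ is free on elements $e_u$ of weight $u\in(j-i)B\cap N$;
\item composition is homogeneous, and modulo $\mg$ it is the product of $\Gamma$.
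\end{itemize}
A {\it reflection} of $\sA$ is an $R$-linear anti-automorphism which sends $i$ to $-i$, and $e_u$ to $\pm e_u$ modulo $\mg$.

We will argue by {\it induction on monomials}. Order the monomials of $R$ by their degree with respect to an ample divisor with positive coefficients. This presents $R$ as a limit of quotients by monomial ideals. Each quotient is an extension of the preceding one by $\Z t^\beta$ for a single $\beta$, and $\mg t^\beta=0$ in it.

\begin{prop}\label{comm-prop}
If a directed deformation $\sA$ has a reflection, then there is an equivariant deformation $\Gamma_R$ with homogeneous isomorphisms $\sA(i,j)\simeq\Gamma_{R,j-i}$, which are compatible with products and equal to the identity modulo $\mg$.
\end{prop}

\Pf. We work over one of the quotients above, with last monomial $t^\beta$, and pass to the limit at the end.

\noindent
{\bf Step 1}. For $\si$ transversal, let $\mathcal S_\si$ be the class of homogeneous morphisms $i\to j$ which reduce to some $e_u$ with $u\in(j-i)Q^\si$. We claim that it admits a calculus of fractions. This is clear modulo $\mg$, and we may assume it modulo $t^\beta$.

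Let $f$ and $s\in\mathcal S_\si$ have a common target. By induction $fs'=sf'+t^\beta g$ with $s'\in\mathcal S_\si$. Choose $s''\in\mathcal S_\si$ and $g'$ with $gs''\equiv sg'$ modulo $\mg$. Then $fs's''=s(f's''+t^\beta g')$. Next, suppose $sf=0$. By induction $fs'=t^\beta g$, and by flatness $sg\equiv0$ modulo $\mg$. So $gs''\equiv0$ for some $s''$, and $fs's''=0$. This proves the claim.

The morphism spaces of the localization are filtered colimits of free modules, hence flat. Modulo $\mg$ they are the sections of $\OO(j-i)$ on the chart of $\si$ in $Y_0$. Let $\OO_\si$ be the endomorphism ring of the object $0$ in the localization.

\noindent
{\bf Step 2}. The rings $\OO_\si$ are commutative. Indeed, assume this modulo $t^\beta$. Then $[f,g]=t^\beta\pi(f,g)$ for an alternating biderivation $\pi$ of $\OO_{Y_0}$, defined on all of $Y_0$. Every derivation of \eqref{chart-eq} preserves each ideal $(x_a)$. So $\pi$ restricts to a bivector field on $Y_v$ which is logarithmic along the toric boundary. Since $Y_v$ is complete, this bivector field is invariant under the torus.

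The reflection induces an anti-automorphism of $\OO_v$. Its reduction multiplies the monomials of $\Z[N_v]$ by signs, so it is a translation of the torus. As the reduction of an anti-automorphism it sends $\pi$ to $-\pi$, and as a translation it preserves $\pi$. Hence $\pi$ vanishes on every component.

\noindent
{\bf Step 3}. The schemes $\Spec\OO_\si$ glue to a flat equivariant deformation of $Y_0$. The localized morphisms from $0$ to $i$ form a line bundle $\LL_i$ lifting $\OO(i)$. For $i\le j$ the map $\sA(i,j)\to\Hom(\LL_i,\LL_j)$ is an isomorphism, since it is one modulo $\mg$ and $H^1(Y_0,\OO(j-i))=0$. Since $H^1(Y_0,\OO)=0$, we can choose equivariant isomorphisms $\LL_i\simeq\LL_1^{\ot i}$ extending those chosen modulo $t^\beta$. Take for $\Gamma_{R,j}$ the limit of the modules $H^0(\LL_1^{\ot j})$.
\ed

\section{The mirror family}

\subsection{Comparison with the Batyrev--Borisov family}

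Let $\Gamma_R$ be an equivariant deformation and $\YY=\Proj\Gamma_R$. By Lemma \ref{ring-lem}(ii), base change to $\Z[t_p]/(t_p^2)$ defines a class in $\bT_p$. We say that $\YY$ satisfies the {\it wall equations} if, for every $p$, this class has coefficient $1$ along every $p$-wall.

\begin{prop}\label{compare-prop}
If $\YY$ satisfies the wall equations, then $\YY\simeq Y(t)$ over $R/\mg_0R$. If in addition the pair is ambient, then $\YY\simeq Y(b)$ over $R$ with $b_p\in t_p(1+\mg_0)$. These isomorphisms are equivariant and preserve $\OO(1)$.
\end{prop}

\Pf. We use induction on monomials. The obstruction to extending an equivariant isomorphism across $t^\beta$ lies in $\bT_{\partial\beta}$. By Lemma \ref{T1-lem} it vanishes unless $\partial\beta\in P\cup\{0\}$. If $\beta=\mathbf 1_p$, it can be computed over $\Z[t_p]/(t_p^2)$, and it vanishes by the wall equations and Lemma \ref{T1-lem}. By Lemma \ref{ring-lem}(i), in all remaining cases $t^\beta$ lies in $\mg_0$ or in some $t_p\mg_0$. This proves the first claim.

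In the ambient case $\bT_0=0$, and an obstruction in $\bT_p$ is removed by adding an integer multiple of $t^\beta$ to $b_p$. In both cases the line bundles $\OO(1)$ are matched at each step because $H^1(Y_0,\OO)=0$. So we obtain isomorphisms of section rings in the limit.
\ed

\subsection{Smoothness}

\begin{prop}\label{smooth-prop}
Suppose that $\YY$ satisfies the wall equations, and let $\kappa$ and $\La$ be as in Theorem A(iii). Then $\YY_\La$ is smooth over $\La$.
\end{prop}

\Pf. By flatness and properness it suffices to treat the fibers over the maximal ideals of $\La$. Each residue field has a valuation with $\val(q)=1$ which is nonnegative on the image of $R$. For $\La=\Z((q))$ this holds because the image of $\Z[[q]]$ is a one-dimensional complete local domain with $q$ in its maximal ideal. Let $K$ be an algebraically closed valued extension with value group $\R$, and let $y$ be a $K$-point of the fiber. We will move $y$ by the torus until it specializes to a smooth point.

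\noindent
{\bf Step 1}. Let $R'=R_0[t_p:p\in P]\subset R$. By Lemma \ref{ring-lem}(i), this Noetherian ring contains all homogeneous elements of $R$. So $\Gamma_R$ is obtained by base change from a graded $R'$-algebra with the same basis. That algebra is generated in degree one: each multiplication map from a symmetric power of the degree one part has a maximal minor which is $\pm1$ modulo $\mg$, and this minor is homogeneous, hence a unit of $R_0$. Thus $\YY$ comes from a flat projective $R'$-scheme $\YY'$, and the torus $\Spec\Z[N]$ acts on $\YY'\to\Spec R'$.

The ring $R'/\mg_0R'$ is the Stanley--Reisner ring of $\Sigma$, and it has the same homogeneous elements as its completion. So Proposition \ref{compare-prop} gives $\YY'\simeq Y(t)$ over this ring. Choose the homogeneous basis $e_u$, $u\in B\cap N$, in degree one so that $e_u$ reduces to the monomial $z^u$ on $Y(t)$.

\noindent
{\bf Step 2}. Let $\Pi=\{m\in M_\R:\kappa_p+\lan m,p\ran\ge0\text{ for all }p\}$ be the polytope of $\kappa$. Choose $m\in\Pi$ maximizing the concave function
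$$m\longmapsto\min_u\bigl(\val e_u(y)-\lan m,u\ran\bigr).$$
Let $U$ be the set of those $u$ which attain the minimum at $m$, and let $\tau$ be the set of $p$ with $\kappa_p+\lan m,p\ran=0$. Since $\kappa$ is ample, $\tau$ is a cone of $\Sigma$. Maximality of $m$ means that
\begin{equation}\label{KKT-eq}
\operatorname{conv}(U)\cap\tau\neq\emptyset.
\end{equation}

Translate $y$ by a $K$-point of the torus which adds $-\lan m,u\ran$ to the valuations of functions of weight $u$. Now $\val t_p=\kappa_p+\lan m,p\ran\ge0$, and $\mg_0$ still has positive valuation. By properness the translated point specializes to a point $\bar y$ of $Y(t)$. At this point $t_p\neq0$ exactly for $p\in\tau$, and $z^u\ne0$ for $u\in U$. The smooth locus of $\YY'\to\Spec R'$ is open and invariant, so it suffices to show that $\bar y$ is a smooth point of its fiber.

\noindent
{\bf Step 3}. Let $\si\in\cS$ be the cone whose orbit contains $\bar y$. Then $U\subset Q^\si$. By \eqref{KKT-eq} and \eqref{polarization-eq} there is a point $u=\sum_{p\in\tau}c_pp$ in $\nabla^\si$, with $c_p\ge0$. For $a\in\si\cap A_k$, \eqref{dual-ell-eq} gives
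$$-1=\lan a,u\ran=\sum_pc_p\lan a,p\ran\ \ge\ -\sum_{p\in P_k}c_p\ \ge\ -1.$$
So both inequalities are equalities. The first equality, for all $a\in\si$, shows that if $p\in P_l$ and $c_p>0$, then the section $y_p=t_pz^px^{A_l}$ does not vanish at $\bar y$. The second shows that $P_k$ contains such a $p$ whenever $\si$ meets $A_k$. If $\si$ does not meet $A_k$, then $x^{A_k}(\bar y)\ne0$, and the equation $x^{A_k}=\sum_{p\in\tau\cap P_k}y_p$ again gives a nonvanishing $y_p$.

Thus for each $k$ there is $p_k\in\tau\cap P_k$ with $y_{p_k}(\bar y)\neq0$. Since $\tau$ is unimodular, there are $m_k\in M$ which equal $1$ on $p_k$ and $0$ on the other rays of $\tau$. The derivative of the $l$th equation along the vector field $m_k$ is $-\delta_{kl}y_{p_k}$. So the Jacobian has rank $r$ at $\bar y$, in every characteristic.
\ed

\subsection{Products of projective spaces}\label{examples-sec}

Let $V=\prod_i\C\PP^{n_i}$, and consider $r$ equations of nonzero multidegrees $(d_{ik})_i$, with $\sum_kd_{ik}=n_i+1$. Choose the partition of $P$ so that $P_k$ contains $d_{ik}$ rays of the $i$th factor.

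\begin{prop}\label{examples-prop}
There is a $\cV$ such that $(V,\cV)$ is a smooth Batyrev--Borisov pair. The pair is irreducible if the equations are indecomposable.
\end{prop}

\Pf. Define $\ell_k$ by the right-hand side of \eqref{ell-eq}, and consider the cone
$$\mathcal K=\{(m,l)\in M_\R\times\R^r:\ l_k\ge\ell_k(m)\text{ for all }k\}.$$
In the coordinates $l_k$ and $c_p=\lan m,p\ran+l_k$, $p\in P_k$, it is given by $l,c\ge0$, together with one equation $\sum c_p=\sum_kd_{ik}l_k$ for each factor, where $p$ runs over the rays of that factor. So the slice $\sum l_k=1$ is built from a point by adding one coordinate at a time, each bounded between $0$ and an integral affine function of the previous ones. Such a polytope is called a Nakajima polytope, and it has a regular unimodular triangulation (\cite{DHZ}, \cite[Cor.\ 2.9]{HPPS}).

The graph of $(\ell_1,\ldots,\ell_r)$ is a union of faces of $\mathcal K$. It projects bijectively to $M_\R$, matching lattice points, and these faces project to the cones of linearity of $\ell=\sum\ell_k$. So the triangulation induces a smooth complete fan $\cS$. It is projective, because the height function of the triangulation becomes strictly convex after adding a large multiple of $\ell$. Its ray generators are the nonzero lattice points of the $\Delta_k$. The function $\ell_k$ is convex, so $E_k$ is nef, with polytope $\operatorname{conv}(P_k\cup\{0\})$. This polytope has no other lattice points, since $V$ is smooth and Fano.

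If $0$ lies in the relative interior of $\nabla_J$, then $\bigcup_{k\in J}P_k$ satisfies a positive linear relation. So it consists of all the rays of some set of factors, and the equations split.
\ed

\section{Relative Fukaya categories of complete intersections}

\subsection{The relative Fukaya category}\label{relFuk-sec}

We will see in Lemma \ref{tailor-lem} that $X$ is smooth and that $D$ has simple normal crossings. Let $T\subset V$ be the open torus and $X^\circ=X\cap T$.

Perutz and Sheridan \cite{PS} define a curved $A_\infty$-category whose objects are closed exact Lagrangians in a large Liouville domain $W\subset X^\circ$. We equip them with spin structures, and with gradings for the residue volume form. The structure maps count holomorphic discs in $X$, weighted by their classes in $H_2(X,X^\circ)$. The category does not depend on the K\"ahler form or on the perturbation data. Its coefficient ring is determined by a cone of semiample divisors supported on $D$. We choose this cone to contain the restrictions of all effective nef toric divisors, with the ample ones with positive coefficients in its interior. The map $H_2(X,X^\circ)\to H_2(V,T)=\Z^P$ then lets us change coefficients to $R$. Modulo $\mg$ we recover the exact Fukaya category of $X^\circ$.

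We write $\FF(X,D)$ for the uncurved category of objects with bounding cochains over $R$. The category $\FF(X,\kappa;\La)$ is obtained by specializing $t^\beta\mapsto q^{\kappa\cdot\beta}$, taking bounding cochains, and inverting $q$.

Suppose that the objects are lifted to the $N$-cover of $X^\circ$ induced by the universal cover of $T$. Then the Floer complexes are graded by $N$. The structure maps are homogeneous, because the boundary of a disc of class $\beta$ represents $\partial\beta\in H_1(T)$.

Let $V^p=V\setminus\bigcup_{p'\ne p}D_{p'}\simeq\C\times(\C^*)^{n-1}$, and let $X^p=X\cap V^p$. This is an affine variety, on which every toric K\"ahler form is exact.

\begin{lem}\label{face-lem}
After the base change $R\to\Z[[t_p]]$, the relative Fukaya category is computed by discs in $X^p$, weighted by their intersection number with $D_p$.
\end{lem}

\Pf. Consider a stable disc whose class is a multiple of $\mathbf 1_p$. By Lemma \ref{ring-lem}(ii), the same is true of each component. A sphere has $\partial\beta=0$, so all sphere components are constant. Genericity of the almost complex structure outside $W$ serves only to exclude nonconstant spheres. For these classes we may therefore use perturbation data which do not depend on interior marked points and agree with the integrable structure outside $W$. Such data can be made regular, since every disc meets $W$, and the usual parametrized moduli spaces compare them with any other choice. By positivity of intersections, the discs being counted are now exactly those in $X^p$.
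\ed

The next lemma is an instance of Fukaya's trick \cite{Fuk}.

\begin{lem}\label{isotopy-lem}
Consider a smooth path of K\"ahler forms on $X^\circ$ or on $X^p$, and of closed graded spin Lagrangians $K_0,\ldots,K_m$. Assume that at each time some primitive of the form makes all the $K_i$ exact. Then the groups $HF^*(K_i,K_j)$, $i<j$, form local systems along the path, compatibly with products.
\end{lem}

\Pf. We use tame almost complex structures which are the integrable one outside a compact set. Exactness and the maximum principle give compactness at each time. At a given time, put the $K_i$ in general position by Hamiltonian isotopies. At nearby times the configuration is then the image of the given one under a $C^1$-small compactly supported diffeomorphism. This diffeomorphism carries regular almost complex structures to regular ones, which are still tame, and it identifies the moduli spaces with their orientations.
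\ed

\subsection{A tropical model}

Write points of $T$ as $z=\exp(x+2\pi i\theta)$, with $x\in N_\R$ and $\theta\in N_\R/N$. The divisor $H_k$ defines a morphism from $V$ to a projective space with coordinates $y_{0,k}$ and $y_a=e^{-\nu\varphi(a)}z^ay_{0,k}$, $a\in A_k$. For each of these coordinates put $w_\bullet=|y_\bullet|^2/|y|^2$, where $|y|$ is the Euclidean norm in the $k$th group. The torus $T$ is the locus where all $w_{0,k}>0$.

Let $h_0(x)$ be the potential of a toric K\"ahler form on $V$ whose moment polytope has $0$ in its interior. For $0<\delta\le1$ and $x_0\in N_\R$ we use the K\"ahler form $\omega$ with potential
$$h(x)=\frac12\sum_k\log\Bigl(1+\sum_{a\in A_k}e^{2\lan a,x\ran-2\nu\varphi(a)}\Bigr)+\delta h_0(x-x_0).$$
Its moment map is $\mu=dh=\sum_aw_aa+O(\delta)$, and $\omega=\lan d\mu\wedge d\theta\ran$. The metric dominates the pullbacks of the Fubini--Study metrics, and the vector fields generating the torus action have bounded length.

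We will choose a small $\eta>0$, then small $\delta,\varepsilon>0$, and then a large $\nu$. The letter $C$ denotes constants independent of these and of $x_0$. We write $o(1)$ for a quantity which, for fixed $\eta$, tends to zero as $\delta,\varepsilon,1/\nu\to0$, uniformly in $x_0$. The parameter $x_0$ matters only in Sec.\ \ref{wall-sec}.

\begin{lem}\label{dominant-lem}
At every point of $V$, the $a\in A$ with $w_a>e^{-2\nu/|A|}$ span a cone of $\cS$. Consequently $\lambda_a(\mu)=w_a+o(1)$ for all $a$.
\end{lem}

\Pf. Suppose that $A'\subset A$ does not span a cone, and write $\sum_{a\in A'}a=\sum n_bb$ in a cone. Convexity of $\ell_k$ gives $\sum_{b\in A_k}n_b\le|A'\cap A_k|$. Strict convexity of $\varphi$ gives $\sum_{A'}\varphi(a)-\sum n_b\varphi(b)\ge1$. So $\prod_{A'}|y_a|$ is at most $e^{-\nu}$ times a monomial in the $|y_\bullet|$ of the same degree in each group. Hence $\prod_{A'}w_a\le e^{-2\nu}$, which proves the first claim. The second follows because $\lambda_a$ is Lipschitz.
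\ed

In the $k$th group let $\|y\|$ be a regularized maximum of $|y_{0,k}|$ and the $|y_a|/4$. It is smooth and homogeneous of degree one, it ignores every argument that is less than half of the largest, and it equals the largest if only that one remains. Let $\chi$ be a smooth nondecreasing function which vanishes exactly on $[0,\eta]$, equals $1$ on $[\sqrt\eta,\infty)$, and satisfies $s\chi'(s)\le4/|\log\eta|$. For $s\in[0,1]$ let $X_s\subset V$ be the common zero set of the smooth sections
$$g_{s,k}=y_{0,k}-\sum_{a\in A_k}\bigl(1-s+s\chi(|y_a|/\|y\|)\bigr)y_a .$$
Thus $X_0=X$. Put $c_0=1/(10+10|A|)$ and $\Omega=\{w_{0,k}\ge c_0\text{ for all }k\}\subset T$.

\begin{lem}\label{tailor-lem}
The $X_s$ are connected symplectic submanifolds, transverse to the toric strata. Symplectic parallel transport gives a symplectomorphism $\Phi:X_1\to X$ which commutes with complex conjugation. The trajectories that start in $\Omega$ stay in $T$.
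\end{lem}

\Pf. At a point of $X_s$, each group contains some $a_k\in A_k$ with $w_{a_k}\ge1/C$. Let $\si$ be a maximal cone containing the cone of Lemma \ref{dominant-lem}, and let $\zeta_k\in N$ be the vector dual to $a_k$ for the basis $\si$. The complex one-parameter subgroup $\zeta_k$ rescales $y_{a_k}$, and otherwise moves only coordinates of size $o(1)$. The sections $g_s-g_0$, and their derivatives along these subgroups, are bounded by $C\sqrt\eta$. So $dg_s$ has a right inverse of norm at most $C$, with values tangent to the stratum. This gives smoothness and transversality.

By the choice of $\chi$ we have $|\bar\partial g_s|\le C/|\log\eta|$. So for a tangent vector $\xi$ to $X_s$, the vector $i\xi$ is within $C|\xi|/|\log\eta|$ of $TX_s$. It follows that $X_s$ is symplectic and that the symplectic projection to $TX_s$ is bounded. Since $|\partial_sg_s|\le C\sqrt\eta$, parallel transport has speed at most $C\sqrt\eta$. The functions $w_{0,k}$ are $C$-Lipschitz, so they stay positive on trajectories that start in $\Omega$.

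Conjugation preserves each $X_s$ and reverses $\omega$, so it commutes with $\Phi$. Finally, as $\nu\to\infty$ the variety $X$ degenerates to the reduced complete intersection $\bigcap H_k$, which is connected because $\bS$ is. So $X$ is connected.
\ed

We construct our Lagrangians in $X_1\cap\Omega$ and move them to $X^\circ$ by $\Phi$, keeping the same names. The invariant volume form on $T$ and the differentials $dg_s$ trivialize the canonical bundles of the $X_s\cap T$, continuously in $s$. So gradings, like weights, may be computed in $X_1$.

\subsection{Lagrangian sections and tori}

On $T$ set $y_{0,k}=1$, and for $x\in N_\R$ put $y_a(x)=e^{\lan a,x\ran-\nu\varphi(a)}$. Let $f(y)=y\chi(y)$ and
$$S=\Bigl\{x\in N_\R:\sum_{a\in A_k}f(y_a(x))=1\ \text{ for all }k\Bigr\}.$$
On $S$ all $y_a\le1$, so $\|y\|=1$. Thus $S\times\{0\}$ is a closed $d$-dimensional submanifold of $X_1\cap\Omega$, and on it $y_a^2/C\le w_a\le y_a^2$.

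Call $a$ {\it active} at $x\in S$ if $y_a(x)\ge\eta$. The active elements span a transversal cone, and the other monomials are cut off near $x$. So if $\lan a,\theta\ran\in\Z$ for all active $a$, then translation by $\theta$ identifies the germs of $X_1$ at $(x,0)$ and $(x,\theta)$. For $\si$ transversal put
$$U_\si=\{x\in S:y_b<\eta\text{ for }b\notin\si\},\qquad K_\si=\{x\in S:y_b\le\eta^2\text{ for }b\notin\si\}.$$

Let $H$ be the convolution of $\varphi$ with a nonnegative bump function of integral $1$ supported in the $\varepsilon$-ball. It is convex, and $-dH$ takes values in $Q$. Define
$$\gamma:S\to Q,\qquad \gamma(x)=-dH(\mu(x)).$$
If $y_a(x)\ge\eta^2$, then by Lemma \ref{dominant-lem} the $\varepsilon$-ball around $\mu(x)$ lies in the star of $a$. There the derivative of $\varphi$ along $a$ is $\varphi(a)$. Hence
\begin{equation}\label{active-eq}
y_a(x)\ge\eta^2\ \Longrightarrow\ \lan a,\gamma(x)\ran=-\varphi(a).
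\end{equation}
In particular $\gamma(S)\subset B$. Put $Z_c=\gamma^{-1}(c)$. If $c$ lies in the relative interior of $Q^\si$, then \eqref{active-eq} gives $Z_c\subset K_\si$.

\begin{lem}\label{acyclic-lem}
(i) $S$ has the integral cohomology of $S^d$.

\noindent
(ii) For every $c\in B$, the set $Z_c$ has the \v Cech cohomology of a point.

\noindent
(iii) If $v$ is a vertex and $c\in Q^v$, then $Z_c$ meets $U_v$.
\end{lem}

\Pf. (i) Consider the map $S\to\bS$, $x\mapsto\sum f(y_a)a$, and its restrictions $K_\si\to\bS\cap\si$. A fiber is defined by fixing some of the $y_a$ in $(\eta,1]$ and bounding the others from above. So it is a compact convex polytope. It is nonempty for large $\nu$, as one sees by taking $x=-\nu c+O(1)$ with $c$ in the relative interior of the appropriate face of $Q$. By the Vietoris--Begle theorem, $H^*(S)=H^*(\bS)$ and $K_\si$ is acyclic. Now use Lemma \ref{cohom-lem}(ii).

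(ii) Let $c$ lie in the relative interior of $Q^\si$, and put $G_c=H(\mu)+\lan\mu,c\ran$. This is a convex function of $\mu$ with differential $c-\gamma$. So the points of $Z_c$ are global minima.

We claim that $G_c|_S$ has no other critical points in $U_\si$. At a critical point, the covector $\operatorname{Hess}h\,(c-\gamma,\cdot)$ is a linear combination of active elements $a$. These lie in $\si$, so they vanish on $c-\gamma$ by \eqref{active-eq}. Since $\operatorname{Hess}h$ is positive definite, $\gamma=c$.

First let $c$ be the barycenter of $Q^\si$. By Lemma \ref{dominant-lem},
$$G_c=\sum_{b\notin\si}\bigl(\varphi(b)+\lan b,c\ran\bigr)w_b+o(1),$$
and the coefficients are positive. So $G_c\le C\eta^4+o(1)$ on $K_\si$, while $G_c\ge\eta^2/C-o(1)$ outside $U_\si$. Therefore
$$Z_c\subset K_\si\subset\{G_c\le\eta^3\}\subset U_\si .$$
By the claim, the gradient flow shows that restriction from $\{G_c\le\eta^3\}$ to $Z_c$ is an isomorphism on \v Cech cohomology. It factors through the acyclic set $K_\si$. So $Z_c$ is acyclic.

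The set of $c$ in the relative interior of $Q^\si$ with $Z_c\ne\emptyset$ is closed. For such a $c$, choose a sublevel set $\mathcal N\subset U_\si$ of $G_c$ which is a neighborhood of $Z_c$. For $c'$ near $c$ we have $Z_{c'}\subset\mathcal N$, and the negative gradient of $G_{c'}$ points inward along $\partial\mathcal N$. By the claim, $\check H^*(Z_{c'})=H^*(\mathcal N)$. So this cohomology does not depend on $c$.

(iii) Approximate $c$ by points $c'$ of the relative interior of $Q^v$. The sets $Z_{c'}$ are nonempty and lie in the compact set $K_v\subset U_v$.
\ed

For $i\in\Z$, a vertex $v$, and $x\in U_v$, define
$$L_i=\{(x',i\gamma(x')):x'\in S\},\qquad T_x=\{x\}\times(N_v\ot\R/N_v).$$
They lie in $X_1\cap\Omega$, by \eqref{active-eq} and the description of the germs above. They are Lagrangian, since $L_i$ lies in the graph of $-i\,dH$ and $T_x$ lies in a fiber of $\mu$. The set $U_v$ is convex. Since $H^1(S)=0$, the $L_i$ are exact for every primitive of $\omega$. Since $H_1(T_x)=N_v$ injects into $H_1(T)$, the torus $T_x$ is exact for some primitive. So Lemma \ref{isotopy-lem} applies to the $L_i$ together with one such torus.

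For $s\in\R$ and $x\in S$, let $\mathfrak l_{s,x}$ be the graph of $s\,d\gamma_x$. It is a Lagrangian subspace of the tangent space to $X_1$ at $(x,0)$, transverse to the {\it vertical} Lagrangian subspace $dx=0$. Translation identifies $\mathfrak l_{i,x}$ with a tangent space of $L_i$. Fix a grading and a spin structure on $L_0$, and extend them over the family $\mathfrak l_{s,x}$. This makes each $L_i$ a graded spin Lagrangian.

Give $T_x$ the translation invariant spin structure, and grade it so that $HF^*(L_0,T_x)$ lies in degree zero. Each $L_i$ meets $T_x$ transversely in one point. The orientation lines of the transverse pairs formed by $\mathfrak l_{s,x}$ and the vertical subspace are a local system on the contractible space $\R\times U_v$. Trivializing it, we get generators
$$\xi_i\in HF^0(L_i,T_x)\simeq\Z .$$

The formula $\theta=i\gamma$ lifts $L_i$ to the $N$-cover. For $i<j$, the intersection $L_i\cap L_j$ is the disjoint union of the sets $Z_{u/(j-i)}$, $u\in(j-i)B\cap N$, and we give this set the weight $u$. Lifting the boundary of a triangle of class $\beta$, with inputs of weights $u,u'$ and output of weight $u''$, we find
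\begin{equation}\label{weight-eq}
u''=u+u'+\partial\beta .
\end{equation}
This agrees with the weights on $R$. In the same way, a triangle of class $\beta$ with sides on $L_i,L_j,T_x$ and a corner of weight $u$ satisfies
\begin{equation}\label{torus-weight-eq}
\lan a,u+\partial\beta\ran=-(j-i)\varphi(a)\qquad\text{for }a\in v.
\end{equation}

\subsection{Calculations in the exact Fukaya category}

\begin{prop}\label{exact-prop}
For $i<j$, the Floer cohomology $HF^*(L_i,L_j)$ in $X^\circ$ lies in degree zero. It has a homogeneous $\Z$-basis $e_u$, $u\in(j-i)B\cap N$, such that for every vertex $v$ and $x\in U_v$,
\begin{equation}\label{action-eq}
\xi_j\cdot e_u=\begin{cases}\xi_i,& u\in(j-i)Q^v,\\ 0,&\text{otherwise.}\end{cases}
\end{equation}
The $e_u$ multiply as the elements $z^u$ of $\Gamma$.
\end{prop}

\Pf. Fix $u$ and put $c=u/(j-i)$. For $x$ near $Z_c$, every active $a$ vanishes on $(j-i)\gamma(x)-u$. So the Lagrangian germs
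$$\theta=i\gamma+s\bigl((j-i)\gamma-u\bigr),\qquad 0\le s\le1,$$
lie in $X_1$. They interpolate between $L_i$ and $L_j$, and for $s>0$ they meet $L_i$ exactly in $Z_c$. This isotopy is generated by the function $(j-i)(G_c-\min G_c)$, which is nonnegative and vanishes exactly on $Z_c$.

Choose a Weinstein neighborhood of $L_i$ whose fibers are vertical along $L_i$. Near $Z_c$ all our germs are graphs, and by the Hamilton--Jacobi equation their generating functions increase with $s$. So near $Z_c$ the Lagrangian $L_j$ is the graph of $-dF$, where $F\ge0$, and $Z_c$ is both the zero set and the critical set of $F$. Here the sign convention is that of the coordinates $(\mu,\theta)$.

After a small perturbation, all generators of weight $u$ have nearly the same action. So the weight $u$ part of the Floer complex is the local Floer complex of $Z_c$, and it computes the Morse cohomology of a small sublevel set of $F$ (see \cite{Flo,Poz}). By Lemma \ref{acyclic-lem}(ii), this is $\Z$ in degree zero. Let $e_u$ be the class $1$, where the brane structures of $L_i$ and $L_j$ are identified by the family $\mathfrak l_{s,x}$.

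The second case of \eqref{action-eq} follows from \eqref{torus-weight-eq}. In the first case, Lemma \ref{isotopy-lem} shows that the answer does not depend on $x\in U_v$, and by Lemma \ref{acyclic-lem}(iii) we may take $x\in Z_c$. Choose the Weinstein neighborhood so that $T_x$ is a fiber. Since $Z_c$ is connected, we can perturb $F$ near $Z_c$ to a Morse function whose only local minimum is $x$. Then $e_u$, $\xi_i$ and $\xi_j$ are represented by the same point. By exactness, a triangle with these corners has area zero, so it is constant. Its linearized operator is a sum of $d$ operators of rank one and index zero, so it is regular. It identifies the orientation lines at $\xi_j$ and $\xi_i$ along the path $\mathfrak l_{s,x}$ used to normalize $e_u$. This gives $\xi_j\cdot e_u=\xi_i$.

By \eqref{weight-eq}, a product $e_{u'}\cdot e_u$ is a multiple of $e_{u+u'}$, and it is zero if there is no such generator. If there is one, then $u$ and $u'$ lie in multiples of a common face $Q^v$, and \eqref{action-eq} shows that the coefficient is $1$.
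\ed

We now pass to $R$. Choose the Floer data so that all generators of $CF^*(L_i,L_i)$ have weight zero. Since $H^2(L_i)=0$, each $L_i$ has a bounding cochain of weight zero. Its coefficients lie in $\mg_0$. Since $H^1(L_i)=0$, the resulting object of $\FF(X,D)$ is unital and unique up to isomorphism.

Let $\CC$ be the full subcategory on these objects. Modulo $\mg$, the cohomology of $hom(L_i,L_j)$ is free. It lies in degree $0$ for $i<j$, in degrees $0$ and $d$ for $i=j$, and in degree $d$ for $i>j$. No two of these degrees are adjacent. So the cohomology over $R$ is free of the same ranks, and homological perturbation replaces $\CC$ by a minimal model, compatibly with weights and base change. Put $\sA(i,j)=HF^0(L_i,L_j)$.

\begin{cor}\label{Y-cor}
The category $\sA$ is a directed deformation of $\Gamma$ with a reflection. Hence it comes from an equivariant deformation $\Gamma_R$.
\end{cor}

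\Pf. Only the reflection remains to be constructed. Complex conjugation is an anti-holomorphic and anti-symplectic involution of $X$. It sends a disc to a disc with the same intersection numbers with the $D_p$ and the opposite order of boundary conditions. So it identifies the relative Fukaya category with the opposite of the one defined by the conjugate auxiliary data. For the signs see \cite[Lem.\ 5.12 and App.\ B]{ShV}; none is attached to $t^\beta$, since the volume form has no zeros or poles along $D$. Conjugation sends $L_i$ to $L_{-i}$, and the weight $u$ part of $L_i\cap L_j$ to the weight $u$ part of $L_{-j}\cap L_{-i}$. Modulo $\mg$ the weight spaces have rank one, so $e_u$ goes to $\pm e_u$. Now apply Proposition \ref{comm-prop}.
\ed

From now on $\YY$ denotes $\Proj\Gamma_R$ for this deformation.

\subsection{Calculations in the relative Fukaya category}\label{wall-sec}

Fix $p\in P_k$ and a $p$-wall $\rho$, with $a,a',v,v',\alpha,\alpha'$ as in Sec.\ \ref{first-order-sec}. For $l\ne k$ let $a_l$ be the element of $\rho\cap A_l$. Fix a point $c_\rho$ in the relative interior of $Q^\rho$. There are finitely many walls, so one $\nu$ will serve for all of them.

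\begin{lem}\label{crossing-lem}
Let $x_0=-\nu c_\rho$, with $\nu$ large. For some $x\in U_v$ and $x'\in U_{v'}$, the tori $\Phi(T_x)$ and $\Phi(T_{x'})$ are Lagrangian isotopic in $X^p$, compatibly with their spin structures.
\end{lem}

\Pf. Translate $V$ so that $x_0$ becomes the origin, and let $\nu\to\infty$. The sections $y_b$, $b\in\rho$, no longer depend on $\nu$, and they do not vanish on $V^p$. The other $y_b$ tend to zero. So on compact subsets of $V^p$ the forms $\omega$ converge smoothly to a K\"ahler form, and for large $\nu$ the manifold $X_1$ is given there by
$$z^{a_l}=1\quad(l\ne k),\qquad [y_{0,k}:y_a:y_{a'}]\in\mathcal Z .$$
Here $\mathcal Z$ is the cut-off line in $\C\PP^2$, minus its two points with $y_ay_{a'}=0$. The cut-off line is isotopic to a line, by the proof of Lemma \ref{tailor-lem}. So $\mathcal Z$ is a cylinder, and the locus above is a principal $N_\rho\ot\C^*$-bundle over it.

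Let $\mu_\rho$ be the moment map of the compact torus $T_\rho\subset N_\rho\ot\C^*$, which has dimension $d-1$. In the limit, $\mu_\rho$ is the moment map of the potential $\delta h_0$. Fix a value which this limit takes on the open orbit of $D_p$. This value is interior to the projection of the corresponding facet of the moment polytope, and so to the projection of the whole polytope. Hence its level set meets every $N_\rho\ot\C^*$-orbit in $V^p$ transversely, in a single $T_\rho$-orbit. For large $\nu$, the level set is therefore a principal $T_\rho$-bundle over any given compact part of $\mathcal Z$. Its restriction to an embedded circle is a Lagrangian torus in $X_1$.

The circles $|y_{a'}/y_{0,k}|=\eta/2$ and $|y_a/y_{0,k}|=\eta/2$ go around the two ends of $\mathcal Z$, so they are isotopic. On the first, $y_a=y_{0,k}$, and the torus over it is $T_x$ for some $x\in U_v$. Likewise the torus over the second is some $T_{x'}$. The $T_\rho$-invariant framings of the intermediate tori show that the invariant spin structures correspond.

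It remains to check that $\Phi$ maps the isotopy into $X^p$. For its points in $\Omega$ this is Lemma \ref{tailor-lem}. At its other points $w_{0,k}\le1/10$, and the equation of $\mathcal Z$ forces $|y_a|,|y_{a'}|\ge|y|/3$. So near these points no monomial of $\rho$ is cut off, and $g_s-g_0$ tends to zero smoothly as $\nu\to\infty$. These points stay in a fixed compact subset of $V^p$, and on them $\Phi$ tends to the identity.
\ed

\begin{prop}\label{wall-prop}
The family $\YY$ satisfies the wall equations.
\end{prop}

\Pf. Change base to $\Z[[t_p]]$. The bounding cochains become zero, and by Lemma \ref{face-lem} we are computing in $X^p$.

For $j$ large, choose a lattice point $u_0\in jQ^\rho$ far from the boundary of this face. Then $u=u_0+\alpha$ and $u'=u_0+\alpha'$ lie in the relative interiors of $jQ^v$ and $jQ^{v'}$. Adding a positive multiple of $p$ to a point of $Q^v$ or $Q^{v'}$ takes it out of $Q$. So the classes $e_u,e_{u'},e_{u_0},e_{2u_0}$ have unique homogeneous lifts over $\Z[[t_p]]$. Since $u+u'=2u_0-p$, equation \eqref{weight-eq} and Proposition \ref{exact-prop} give, for the objects $L_0,L_j,L_{2j}$,
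$$e_{u_0}\cdot e_{u_0}=e_{2u_0},\qquad e_{u'}\cdot e_u=c\,t_p\,e_{2u_0}$$
with $c\in\Z$. The functions $e_u/e_{u_0}$ and $e_{u'}/e_{u_0}$ lift $z^\alpha$ and $z^{\alpha'}$. So $c$ is the coefficient along $\rho$, and we must show that $c=1$.

Set $t_p=1$, which gives ordinary Floer cohomology in $X^p$. By Lemma \ref{isotopy-lem}, $c$ does not depend on $x_0$, so we may use Lemma \ref{crossing-lem}. As $\lan a,p\ran\neq0$, the group $N_v$ injects into $H_1(V^p)=N/\Z p$. So each torus in the isotopy is exact for some primitive. By Lemma \ref{isotopy-lem}, there are isomorphisms
$$HF^*(L_i,T_x)\simeq HF^*(L_i,T_{x'}),\qquad \xi_i\mapsto\epsilon_i\xi_i',\qquad \epsilon_i=\pm1,\quad i=0,j,2j,$$
which commute with the action of the morphisms between the $L_i$.

By \eqref{torus-weight-eq}, if a class has its weight in a multiple of $Q^v$, the triangles computing its action on $T_x$ avoid $D_p$. So the first case of \eqref{action-eq} remains true in $X^p$, and similarly for $v'$. The class $e_{u_0}$ acts by $1$ on both tori, so $\epsilon_0=\epsilon_j=\epsilon_{2j}$. Hence $e_{u'}$, which acts by $1$ on $T_{x'}$, also acts by $1$ on $T_x$. The classes $e_u$ and $e_{2u_0}$ act by $1$ on $T_x$ as well. Therefore $c=1$.
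\ed

\section{Homological mirror symmetry}

\subsection{The mirror functor}

\begin{prop}\label{functor-prop}
There is an $R$-linear quasi-equivalence $D^\pi\CC\simeq\Perf(\YY)$ which sends $L_i$ to $\OO(i)$.
\end{prop}

\Pf. {\bf Step 1}. For degree reasons, the minimal $A_\infty$-structure has no higher products on morphisms between $L_{i_0},\ldots,L_{i_m}$ with $i_0<\ldots<i_m$. So an object $K$ defines an $A_\infty$-module $i\mapsto hom(L_i,K)$ over the ordinary category $\sA$. Let $\Psi(K)$ be its derived tensor product with the $\sA$-module of sheaves $i\mapsto\OO(i)$, that is, the bar complex
$$\Psi(K)=\bigoplus_{i_0<\ldots<i_m}hom(L_{i_m},K)\ot\sA(i_{m-1},i_m)\ot\ldots\ot\sA(i_0,i_1)\ot\OO(i_0)[m].$$
This defines an $A_\infty$-functor to bounded above complexes of flat quasicoherent sheaves on $\YY$. It commutes with base change, and it makes sense on any larger category containing the $L_i$.

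On the open set where a section $s\in\Gamma_{R,1}$ does not vanish, the module $i\mapsto\OO(i)$ is the colimit of the free modules $\sA(j,\cdot)$, as $j\to-\infty$, under multiplication by $s$. So the cohomology of $\Psi(K)$ is the sheaf associated with the graded $\Gamma_R$-module $\bigoplus_iHF^*(L_{-i},K)$. In particular $\Psi(L_i)\simeq\OO(i)$, and $\Psi$ is an isomorphism on morphisms of degree zero.

\noindent
{\bf Step 2}. It remains to treat the maps $HF^d(L_j,L_i)\to H^d(\YY,\OO(i-j))$ for $i\le j$. Both sides are free of the same finite rank, and every maximal ideal of $R$ contains $\mg$. So it suffices to prove injectivity in the exact Fukaya category over a finite prime field $\Bbbk$. By Poincar\'e duality, a nonzero element of $HF^d(L_j,L_i)$ can be composed with an element of $HF^0(L_i,L_j)$ to give the generator of $HF^d(L_i,L_i)$. So we only need to show that $\Psi$ does not kill this generator.

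\noindent
{\bf Step 3}. Add a torus $T_x$, $x\in U_v$, to the exact category, using a primitive for which it is exact. By \eqref{action-eq}, $\Psi(T_x)=\OO_y$, where $y$ is the identity element of the open orbit of $Y_v$. This is a smooth point of $Y_0\ot\Bbbk$.

A class $\zeta\in HF^1(T_x,T_x)=\Hom(N_v,\Bbbk)$ defines a self-extension of $T_x$, namely $T_x$ with the local system $\Bbbk[\epsilon]/(\epsilon^2)$ of holonomy $1+\epsilon\zeta$. Fix a lattice point $u_v\in Q^v$. Lifting triangles to the $N$-cover shows that, in suitable bases, a class $e_u$ with $u\in(j-i)Q^v$ acts on this object by $1\pm\epsilon\zeta(u-(j-i)u_v)$, with a sign independent of $u$. So $\Psi$ sends this object to the structure sheaf of the tangent vector $\pm\zeta$ at $y$. Hence $\Psi$ is an isomorphism $HF^1(T_x,T_x)\to\Ext^1(\OO_y,\OO_y)$. Both endomorphism algebras are exterior algebras on these spaces, so $\Psi$ is an isomorphism in degree $d$ as well.

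Let $\xi_i^\vee\in HF^d(T_x,L_i)$ be dual to $\xi_i$. Then $\xi_i\cdot\xi_i^\vee$ generates $HF^d(T_x,T_x)$, so $\Psi(\xi_i)$ and $\Psi(\xi_i^\vee)$ are nonzero. They span the one-dimensional spaces $\Hom(\OO(i),\OO_y)$ and $\Ext^d(\OO_y,\OO(i))$. By Serre duality, $\Psi(\xi_i^\vee\cdot\xi_i)\ne0$ in $H^d(Y_0\ot\Bbbk,\OO)$.

Thus $\Psi$ is cohomologically fully faithful on $\CC$. The line bundles $\OO(i)$ split-generate $\Perf(\YY)$, since $\OO(1)$ is ample.
\ed

\subsection{Generation}

Let $\kappa$ and $\La$ be as in Theorem A(iii), and put $\FF=\FF(X,\kappa;\La)$. We use the following results of Sheridan \cite[Sec.\ 1.5]{Sh25}. There are a closed--open map $\mathcal{CO}:QH^*(X)\to HH^*(\FF)$, which is unital, an open--closed map $\mathcal{OC}:HH_*(\FF)[-d]\to QH^*(X)$, and a morphism $\mathcal{CY}:\FF[-d]\to\FF^!$ from the diagonal bimodule to the inverse dualizing bimodule. The composite $\mathcal{CO}\circ\mathcal{OC}$ equals
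\begin{equation}\label{cardy-eq}
HH_*(\FF)[-d]\xrightarrow{\ \mathcal{CY}\ }HH_*(\FF,\FF^!)\longrightarrow HH^*(\FF),
\end{equation}
where the second arrow is the canonical map. This is proved before inverting $q$, and it persists afterwards. It implies Abouzaid's criterion \cite{Ab10}: a full subcategory split-generates $\FF$ if the image of its Hochschild homology under $\mathcal{OC}$ contains $1$.

\begin{prop}\label{generation-prop}
The objects $L_i$ split-generate $\FF$.
\end{prop}

\Pf. Put $\CC_\La=\CC\ot_R\La$. By Proposition \ref{functor-prop} and base change, it is Morita equivalent to $\Perf(\YY_\La)$. So its bimodules are identified with quasicoherent complexes on $\YY_\La\times_\La\YY_\La$ (see \cite[Thm.\ 8.9]{Toen}). By Propositions \ref{wall-prop} and \ref{smooth-prop}, $\YY_\La$ is smooth, and we saw that its canonical bundle is trivial. Hence $\CC_\La$ is homologically smooth, $\CC_\La^!\simeq\CC_\La[-d]$, and $HH^0(\CC_\La)=H^0(\YY_\La,\OO)=\La$. In particular, the restriction $\CC_\La[-d]\to\CC_\La^!$ of $\mathcal{CY}$ is $c$ times an isomorphism, for some $c\in\La$.

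The morphism $\mathcal{CY}$ counts discs with two outputs. Its term of length zero at $L_0$ gives a map of rank one modules
$$HF^d(L_0,L_0)\to HF^d(L_0,L_0)\ot HF^d(L_0,L_0),$$
which is defined over $R$. Modulo $\mg$ it is the coproduct on $H^*(L_0;\Z)$, which is $\pm1$ in this degree. So the map is an isomorphism. Over $\La$ it is divisible by $c$, so $c$ is a unit.

For a homologically smooth category the second arrow of \eqref{cardy-eq} is an isomorphism. So $\mathcal{CO}\circ\mathcal{OC}$ maps $HH_*(\CC_\La)$ onto $HH^*(\CC_\La)$. In degree zero it factors through $QH^0(X)$, which is $\La\cdot1$ because $X$ is connected. Hence the image of $\mathcal{OC}$ contains $1$, and the criterion applies.
\ed

\subsection{Proofs of Theorems A and B}$\phantom{x}$

\noindent
{\bf Proof of Theorem A:} Let $\YY$ be the family given by Corollary \ref{Y-cor}. It satisfies the wall equations by Proposition \ref{wall-prop}. Part (i) follows from Proposition \ref{compare-prop} and Lemma \ref{ambient-lem}. Part (ii) is Proposition \ref{functor-prop}.

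For (iii), $\YY_\La$ is smooth by Proposition \ref{smooth-prop}, and its canonical bundle is trivial. Since $\La$ is regular, $\Perf(\YY_\La)=D^b(\Coh\YY_\La)$. This category is equivalent to $D^\pi\CC_\La$, which is all of $D^\pi\FF(X,\kappa;\La)$ by Proposition \ref{generation-prop}.
\ed

\noindent
{\bf Proof of Theorem B:} Proposition \ref{examples-prop} gives an irreducible smooth Batyrev--Borisov pair $(V,\cV)$. Every K\"ahler class of $V$ is represented by a toric divisor with positive coefficients. So (i) follows from Theorem A(iii).

For $V=\C\PP^n$ all $H_k$ are ample, so $\YY\simeq Y(b)$. In this case $R_0=\Z[[t_0t_1\cdots t_n]]$, and the product $t_0t_1\cdots t_n$ specializes to $q$. The functions $Z_i=b_{p_i}z^{p_i}$ identify the open torus of $\cV_\La$ with the locus $\prod Z_i=\prod b_{p_i}$. The series $\psi=\prod b_{p_i}$ lies in $q+q^2\Z[[q]]$. The variety $\YY_\La$ is smooth and connected, and it meets the torus in the nonempty locus displayed in (ii). So it is a compactification of that locus.

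For (iii), exchange the roles of $\Sigma$ and $\cS$. In the new pair all $E_k$ are ample, so it is irreducible and ambient by Lemma \ref{ambient-lem}. By Theorem A, the mirror is the smooth complete intersection $Y(b)_\La$ in the original product of projective spaces.
\ed

\end{document}
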